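\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{conj*}{Conjecture}
\newtheorem*{thmA}{Theorem \ref{thm_main}}
\newtheorem*{corA}{Corollary \ref{cor_dim}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notat}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PU}{\mathrm{PU}(2,1)}
\newcommand{\T}{\mathcal{T}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\rim}{\mathrm{rim}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Monotonicity of translation lengths in complex hyperbolic triangle groups with small angles}
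\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Schwartz conjectured in 2002 that the translation length of every element of a triangle group decreases when the group is deformed in $\PU$, from its $\RR$-Fuchsian representation to the end of its critical interval. We prove this conjecture, on the whole critical interval, for the ideal triangle group and for all $(p_1,p_2,p_3)$ triangle groups with sufficiently large orders. We first control the limit sets of the ideal groups from the visual spheres of their cusps. We then follow the estimates as the parabolic elements are deformed into elliptic elements of large order. For finite orders, we deduce that the Hausdorff dimension of the limit set is strictly increasing.
\end{abstract}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

This article belongs to the study of deformations of Fuchsian groups in complex hyperbolic geometry. The simplest examples come from the triangle groups
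\[
\langle I_1,I_2,I_3\mid I_1^2=I_2^2=I_3^2=(I_2I_3)^{p_1}=(I_3I_1)^{p_2}=(I_1I_2)^{p_3}=1\rangle ,
\]
where $3\le p_1\le p_2\le p_3\le\infty$ and an infinite exponent gives no relation. The representations by complex reflections in the sides of a triangle with angles $\pi/p_i$ form a path $\rho_\theta$, $\theta\ge0$, which starts at the $\RR$-Fuchsian representation. The \emph{critical interval} $[0,\theta_c]$ is the largest initial interval on which neither $W_A=I_1I_3I_2I_3$ nor $W_B=I_1I_2I_3$ is elliptic. For the ideal group, where $p_1=\infty$, its meaning is given by the following result of \cite{GP,S01}.

\begin{thm*}[Goldman--Parker, Schwartz]
Let $p_1=\infty$ and $\theta_0=\arccos(-\frac{61}{64})$. Then $\rho_\theta(W_B)$ is loxodromic for $\theta<\theta_0$, parabolic for $\theta=\theta_0$ and regular elliptic for $\theta>\theta_0$. The representation $\rho_\theta$ is discrete and faithful if and only if $\theta\le\theta_0$.
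\end{thm*}

In \cite{S07}, Schwartz extends the discreteness statement to all triples with $p_1$ sufficiently large, by Dehn surgery. The $(3,3,n)$ groups are treated by Parker, Wang and Xie in \cite{PWX}. Besides discreteness, Schwartz's ICM address \cite{S02} predicts how the geometry varies \emph{inside} the critical interval. Denote by $\ell_\theta(W)$ the translation length of $\rho_\theta(W)$.

\begin{conj*}[Schwartz, Conjecture 5.4 of \cite{S02}]
For every $W$ of infinite order, the function $\theta\mapsto\ell_\theta(W)$ decreases monotonically on the critical interval.
\end{conj*}

He relates this to conjectures of Sandler \cite{Sa98} on traces in the ideal group. He returns to the question in the notes \cite{S25}, which report more extensive experiments, formulate further conjectures and sketch a partial result in their support. The trace formulas of Sandler \cite{Sa95} and Pratoussevitch \cite{Pr} allow one to study any given word. The domination theorems of Deroin and Tholozan \cite{DT} and of Barman and Gongopadhyay \cite{BG} treat all words at once, but they compare a representation with a Fuchsian one. To our knowledge, the conjecture was not known for any triple, not even for the ideal group. We consider two questions:
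\begin{enumerate}
\item Does monotonicity hold for the ideal group, up to the last discrete representation?
\item Does it survive when the cusps are replaced by points of large finite order?
\end{enumerate}
We answer both in the affirmative.

\begin{thmA}
There is an integer $p_0$ such that Schwartz's monotonicity conjecture holds whenever $p_0\le p_1\le p_2\le p_3\le\infty$, and in particular for the ideal triangle group. More precisely, $\ell_\theta(W)$ is strictly decreasing on $[0,\theta_c]$ for every $W$ that is not conjugate into a subgroup $\langle I_i,I_j\rangle$.
\end{thmA}

The elements of $\langle I_i,I_j\rangle$ have translation length $0$ for all $\theta$. The proof gives a lower bound for the speed of decrease, which has the following consequence.

\begin{corA}
If $p_0\le p_1\le p_2\le p_3<\infty$, the Hausdorff dimension of the limit set of $\rho_\theta$, for the Carnot metric, is strictly increasing on $[0,\theta_c[$.
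\end{corA}

We do not prove the conjecture for all triples. The integer $p_0$ comes from a compactness argument and is not explicit, and the case $p_1<p_0$ remains open.

We borrow the language of visual spheres from the article \cite{A} of Acosta on the surgeries of the Whitehead link complement. He deforms a parabolic element into an elliptic or loxodromic one. He controls infinitely many bisectors at once by projecting them to the \emph{visual sphere} of its fixed point, the space of complex lines through that point, on which the element acts by a translation, a rotation or a homothety. We use this language for the limit set instead of the faces of a domain. We write the derivative of $\ell_\theta(W)$ as a sum over the triangles crossed by the axis of $W$. The sign of each term is read in the visual sphere of a cusp, and a trapping region for the limit set shows that each negative term is compensated by the next one.

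The passage from the ideal group to large orders follows the plan of \cite{S07}, although we do not use the surgery theorem. Trapping regions also appear in the new proof of the Goldman--Parker conjecture by Gongopadhyay and Pratoussevitch \cite{GoP}. Their region is built to prove discreteness and is different from ours.

\paragraph{Outline of the article}
In Part \ref{part1}, we introduce the representations, and coordinates adapted to the visual sphere of a cusp. In Part \ref{part2}, we compute the derivative of a translation length and study the long words of the two simplest kinds. Part \ref{part3} contains the proof. Section \ref{sect_strategy} gives the statements and isolates three conditions, and Section \ref{sect_proof} deduces the results from them. The conditions are checked in Sections \ref{sect_TR}, \ref{sect_CO} and \ref{sect_SE}.

\part{Geometric background}\label{part1}

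\section{Triangle groups and their galleries}

A general reference for the complex hyperbolic plane is \cite{G}.

\subsection{The representations}

Indices of generators are taken modulo $3$. Let $a_i=2\cos(\pi/p_i)$, $z=e^{i\theta}$, $\zeta=e^{i\theta/3}$ and $c=\cos\theta$. On $\CC^3$, with basis $\alpha_1,\alpha_2,\alpha_3$, consider the Hermitian form, linear in the first variable, given by
\[
\ip{\alpha_i}{\alpha_i}=2,\qquad \ip{\alpha_{i+1}}{\alpha_{i+2}}=-a_i\zeta .
\]
It has signature $(2,1)$ when $a_1^2+a_2^2+a_3^2+a_1a_2a_3c>4$. We let $I_i$ act by $y\mapsto y-\ip{y}{\alpha_i}\alpha_i$. This defines $\rho_\theta$; the angular invariant of \cite{Pr} is $\pi\pm\theta$. Writing $\zeta^{-1}$ for $\bar\zeta$, the matrices are also defined for complex $\theta$. We normalize the metric so that $\ell_\theta(W)$ is twice the logarithm of the spectral radius of $\rho_\theta(W)$.

\subsection{Galleries, blocks and syllables}

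For all values of the $p_i$, we use the tessellation of the real hyperbolic plane by the reflections of an ideal triangle. Its triangles are indexed by the elements $g$ of $\ZZ/2*\ZZ/2*\ZZ/2$. Their sides are labelled $1,2,3$, and $v_i$ is the vertex opposite to side $i$. To \emph{read} a vector $y$ in the triangle $g$ is to consider $\rho_\theta(g)^{-1}y$. Side $i$ of $g$ carries the function $Q(y)=|\ip{y}{\rho_\theta(g)\alpha_i}|^2$, which depends only on the edge.

A \emph{gallery} is a sequence of adjacent triangles without backtracking, that is, a reduced word. Each of its edges divides the vertices into two closed arcs, \emph{behind} it and \emph{beyond} it.

\begin{defn}
The \emph{pivot} of a triangle in a gallery is the vertex common to its entry and exit edges. A \emph{block} is a maximal sequence of consecutive triangles with the same pivot. It is \emph{short} if it has one triangle, and \emph{long} otherwise. The first and last triangles of the long blocks are the \emph{cuts}. The \emph{type} of a cut consists of the two letters before it and the two letters after it. The word between two consecutive cuts is a \emph{syllable}.
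\end{defn}

A syllable inside a long block is \emph{alternating}, such as $1212\cdots$. A syllable between two long blocks is \emph{cyclic}: it is a subword of $123123\cdots$ or of $321321\cdots$.

\begin{defn}
A cyclically reduced word $W$ is \emph{admissible} if it contains the three letters and if every subword of $\cdots WWW\cdots$ that avoids the letter $i$ has length at most $p_i$. We denote by $b(W)$ the number of blocks in a period of its gallery.
\end{defn}

If an element is not conjugate into a subgroup $\langle I_i,I_j\rangle$, a shortest word in its conjugacy class is admissible. An admissible word without long blocks is conjugate to a power of $W_B$.

\subsection{Hermitian coordinates}

Let $0<\theta<\pi$. For $y=\sum a_iu_i\alpha_i$, define real numbers $P_i,\xi_i,\eta_i$ and $\Phi$ by
\[
P_i=|u_i|^2,\qquad Z_i:=\zeta u_{i+1}\bar u_{i+2}=\xi_i+\eta_iz,\qquad \Phi=\eta_1+\eta_2+\eta_3 .
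\]
We call $\by=(P_i,\xi_i,\eta_i)\in\RR^9$ the \emph{data} of $y$. They are linear coordinates for the Hermitian matrix $(u_i\bar u_j)$. For $\theta=0$, data will be defined as limits. Every Hermitian form is a linear function of the data. In particular, we write $|\ip{y}{x}|^2=\bx^*\by$.

\begin{lem}\label{lem_reflection}
Let $r_1=a_2a_3/a_1$. The data of $I_1y$, denoted with primes, have the same $P_2,P_3,\xi_1,\eta_1$ as those of $y$, and
\begin{gather*}
\eta_2'=r_1\xi_1-\eta_2,\quad \eta_3'=r_1\xi_1-\eta_3,\quad
\xi_2'=r_1(P_3+\eta_1)-\xi_2,\quad \xi_3'=r_1(P_2+\eta_1)-\xi_3,\\
P_1'=P_1+r_1^2(P_2+P_3+2\eta_1)-2r_1(\xi_2+\xi_3)+r_1c\,(\Phi'-\Phi).
\end{gather*}
\end{lem}

\begin{proof}
Only $u_1$ changes, and $u_1'=-u_1+r_1(\bar\zeta u_2+\zeta u_3)$. We expand, using $\zeta^2u_3\bar u_2=z\bar Z_1=\eta_1+\xi_1z$ and $\Phi'-\Phi=2(r_1\xi_1-\eta_2-\eta_3)$.
\end{proof}

Thus, when $y$ is read in all the triangles, $P$ is a function on the vertices, $\xi$ and $\eta$ are functions on the edges, and $\Phi$ is a function on the triangles. Notice that $c$ appears only once in these formulas.

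\section{The visual sphere of a cusp}

In this section the group is ideal and $y$ is a null vector.

\begin{notat}
Let $\sigma=1+c$, $\beta=1-c$ and $t=\beta/\sigma$, so that $\sigma=2/(1+t)$ and $\beta=2t/(1+t)$. The critical interval is $\sigma\in[\sigma_0,2]$, or $t\in[0,t_0]$, with $\sigma_0=\frac3{64}$ and $t_0=\frac{125}3$. On each edge, let $h=\xi+\eta$ and $d=\xi-\eta$.
\end{notat}

The equation $\ip yy=0$ reads $\sum P_i=2\sum\operatorname{Re}Z_i$. Expanding $\ip y{\alpha_1}=4(u_1-\bar\zeta u_2-\zeta u_3)$ with this relation gives
\begin{equation}\label{eq_Q}
Q=32\,\sigma h .
\end{equation}
Each vertex defines a \emph{cusp}, the null vector orthogonal to the polar vectors of its edges. In a triangle containing it, the cusp $v_3$ has data $P_1=P_2=\xi_3=1$, the other six being zero. By Lemma \ref{lem_reflection}, its data in every triangle are polynomials in $\sigma$. This defines them for $\sigma=2$, where the identities below hold by continuity. For a null vector $y$, we have $P_v=0$ exactly when $y$ is proportional to the cusp $v$.

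\subsection{Corners}

To the corner of a triangle at $v_i$ we attach the quantities
\begin{gather*}
\lambda=d_{i+1}+d_{i+2},\qquad \mu=2P_i-\lambda,\qquad J=\mu-\lambda,\\
\Delta=2\mu\eta_i-(\eta_{i+1}-\eta_{i+2})^2,\qquad \Psi=\eta_{i+1}+\eta_{i+2}-\eta_i,\qquad C=\mu+d_i .
\end{gather*}
The form $\Psi$ is a Hermitian analogue of the skew form attached to a Coxeter element in \cite{RS}. If two triangles share an edge, we say that the corner of the first at one endpoint is \emph{linked} to the corner of the second at the other endpoint.

\begin{lem}\label{lem_corners}
Linked corners have the same $\Psi$ and the same $C$. Let $\T$ and $\T'$ share an edge with coordinate $\eta$. For the two corners opposite to this edge, we have
\begin{equation}\label{eq_mu}
\mu'-\mu=4\sigma(2\Phi+\Phi')-3J=3J'-4\sigma(\Phi+2\Phi'),\qquad \Delta'-\Delta=2\eta\,(\mu'-\mu).
\end{equation}
\end{lem}

\begin{proof}
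Suppose that the edge has label $1$, and index the corners by their vertices. Lemma \ref{lem_reflection} gives
\[
d_2'=2P_3-2d_1-d_2,\qquad d_3'=2P_2-2d_1-d_3,\qquad \eta_2'-\eta_3'=\eta_3-\eta_2 .
\]
The last equality gives $\Psi_2'=\Psi_3$ and the formula for $\Delta$. Since $\mu_2'=\lambda_2$, we get $C_2'=d_1+d_3+d_2'=C_3$.

The equation $\ip yy=0$ is equivalent to $J_1+J_2+J_3=4\sigma\Phi$. Hence $\lambda_1'-\lambda_1=J_2+J_3=4\sigma\Phi-J_1$. By symmetry, this also equals $J_1'-4\sigma\Phi'$. We conclude with $\mu=\lambda+J$.
\end{proof}

\subsection{Coordinates around a vertex}

Let $v$ be a vertex with $P_v>0$, and scale $y$ so that $P_v=1$. Number the triangles around $v$ as $\T_k$, $k\in\ZZ$, and let the edge $k+\frac12$ separate $\T_k$ from $\T_{k+1}$. The side of $\T_k$ opposite to $v$ is its \emph{rim}. Here, an index $k$ refers to the triangle $\T_k$ or to its corner at $v$.

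\begin{prop}\label{prop_star}
There are real numbers $X,Y,R$ such that, with $N=\frac14(1+tY^2)$,
\begin{equation}\label{eq_h}
h_{k+1/2}=(k+\tfrac12-X)^2+N-\tfrac14,\qquad d_{k+1/2}=\tfrac12+(-1)^k\bigl(R-(k+\tfrac12-X)Y\bigr).
\end{equation}
In $\T_k$ we have $\lambda_k=1-(-1)^kY$, $\mu_k=1+(-1)^kY$ and $\Delta=(1-Y^2)N-R^2$. Setting
\[
m=k-X,\quad M_k=m^2+N,\quad R_k=(-1)^kR,\quad \delta_k=\mu_km-R_k,\quad e_k=\lambda_km+R_k,
\]
we have moreover
\begin{align}
2\eta_{k\pm1/2}&=M_k-\tfrac12\lambda_k\pm\delta_k,\label{eq_eta}\\
2\eta_\rim&=\mu_km^2-2R_km+\lambda_kN,\label{eq_rim}\\
2\Psi_k+\lambda_k&=\lambda_km^2+2R_km+\mu_kN,\label{eq_psi}\\
C_k=\mu_k+d_\rim&=\mu_k-\tfrac14\lambda_k^2+(m-e_k)^2+2\sigma\,\eta_{k+1/2}\,\eta_{k-1/2}.\label{eq_C}
\end{align}
\end{prop}

\begin{proof}
Lemma \ref{lem_reflection} gives $h_{\nu+1}+h_{\nu-1}=2+2h_\nu$ and $d_{\nu+1}+d_{\nu-1}=2-2d_\nu$. The general solution is \eqref{eq_h}, with $N$ arbitrary. Denote by $\pm$ the edges $k\pm\frac12$. Then
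\[
h_\pm=M_k\pm m,\qquad d_\pm=\tfrac12\lambda_k\mp(m-e_k),\qquad \delta_k+e_k=2m .
\]
The identity $Z_+Z_-=z\bar Z_\rim$ gives
\[
2\eta_\rim=h_+d_-+h_-d_+,\qquad d_\rim=2\sigma\eta_+\eta_--d_+d_- .
\]
The formulas \eqref{eq_eta}--\eqref{eq_C} and the value of $\Delta$ follow by substitution. It remains to find $N$. At the two other vertices, $2P=2|Z_\pm|^2=\sigma h_\pm^2+\beta d_\pm^2$. We also have $2\operatorname{Re}Z_\pm=\sigma h_\pm+\beta d_\pm$ and $2\operatorname{Re}Z_\rim=\sigma h_+h_--\beta d_+d_-$. So $\ip yy=0$ becomes $4\sigma N=\sigma+\beta Y^2$.
\end{proof}

\begin{rem}
Let $w=X+\frac i2\sqrt t\,Y$. By \eqref{eq_Q}, $Q_\nu=32\sigma|w-\nu|^2$. Thus $w$ is the coordinate of $y$ in a chart of the visual sphere of $v$ in which the mirrors through $v$ are the half-integers. Reversing the numbering changes the signs of $X$, $R$ and $\delta_0$.
\end{rem}

When working around $v$, we write $\lambda=1-Y$ and $\mu=1+Y$. The following facts are immediate from Proposition \ref{prop_star}:
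\begin{equation}\label{eq_slopes}
\lambda_k(2\Psi_k+\lambda_k)=e_k^2+\Delta,\qquad
\mu k+\delta_0=\begin{cases}\delta_k&\text{for $k$ even,}\\ e_k&\text{for $k$ odd.}\end{cases}
\end{equation}
If $\Delta\ge0$, then $|Y|\le1$ and $\sigma N\le\frac12$. In this case the quadratic polynomials \eqref{eq_rim} and \eqref{eq_psi} are nonnegative, and their sum is $2M_k$. Hence
\begin{equation}\label{eq_phi}
\eta_\rim\ge0,\qquad M_k-\tfrac12\lambda_k\le\Phi_k\le2M_k-\tfrac12\lambda_k .
\end{equation}

\begin{defn}
Let $y$ be a cusp and $v$ another vertex. A \emph{gate} of $v$ is a triangle at $v$ whose rim separates $v$ from $y$ or has $y$ as an endpoint. The \emph{gate coordinates} are those for which $\T_0$ is a gate, with either direction of numbering.
\end{defn}

\part{Variation of the translation lengths}\label{part2}

\section{A formula for the derivative}

The orders $p_i$ are again arbitrary. Let $(\T_n)$ be a gallery, whose edge $n+\frac12$ separates $\T_n$ from $\T_{n+1}$. For non-orthogonal vectors $x$ and $y$, set
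\[
D_n(x)=Q_{n-1/2}(x)-Q_{n+1/2}(x),\qquad \tau_n=\frac{\Phi_n(y)\,D_n(x)}{|\ip xy|^2}.
\]

\begin{prop}\label{prop_derivative}
Let $\bB$ be the matrix, polynomial in $c$, that takes data in $\T_0$ to data in $\T_k$. Read $y$ in $\T_0$ and $x$ in $\T_k$. Then
\begin{equation}\label{eq_sum}
\sum_{n=0}^k\tau_n=\frac1{a_1a_2a_3}\,\frac{\bx^*(\partial_c\bB)\by}{\bx^*\bB\by}+\frac{\Phi_0(y)Q_{-1/2}(x)-\Phi_k(y)Q_{k+1/2}(x)}{\bx^*\bB\by}.
\end{equation}
Suppose that the gallery is that of $\cdots WWW\cdots$, and that $\rho_\theta(W)$ is loxodromic with attracting point $x$ and repelling point $y$. Then
\begin{equation}\label{eq_length}
\partial_c\ell(W)=a_1a_2a_3\sum_{\text{one period}}\tau_n .
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{lem_reflection}, the derivative of the matrix of $I_1$ sends $\by$ to $r_1(\Phi'-\Phi)$ times the data of $a_1\alpha_1$. Since $r_1a_1^2=a_1a_2a_3$, the Leibniz rule gives
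\[
\bx^*(\partial_c\bB)\by=a_1a_2a_3\sum_{n=0}^{k-1}Q_{n+1/2}(x)\bigl(\Phi_{n+1}(y)-\Phi_n(y)\bigr).
\]
Summation by parts gives \eqref{eq_sum}. If $k$ is the length of $W$, then $e^{\ell(W)}$ is a simple eigenvalue of $\bB$, with eigenvectors $\by$ and $\bx^*$. Its logarithmic derivative is $\bx^*(\partial_c\bB)\by/\bx^*\bB\by$. The boundary terms cancel over a period, which gives \eqref{eq_length}.
\end{proof}

\section{Long syllables}

\begin{defn}
A \emph{degenerating sequence} $(\rho_n)$ is a sequence of representations with $p_1\to\infty$ (the value $\infty$ is allowed), whose parameters $\theta_n$ lie in the interiors of the critical intervals and converge to some $\theta_*$. We denote by $\rho_*$ the ideal representation with parameter $\theta_*$.
\end{defn}

Being regular elliptic is an open condition, so $\limsup\theta_c\le\theta_0$ and $\theta_*\in[0,\theta_0]$.

\begin{lem}\label{lem_WB}
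For large $n$, $\rho_n(W_B)$ is loxodromic and $\partial_c\ell(W_B)$ is bounded below by a positive constant.
\end{lem}

\begin{proof}
In the ideal group, $W_B=(I_1\Omega)^3$, where $\Omega\alpha_i=\alpha_{i+1}$. The matrix $I_1\Omega$ has trace $2\bar\zeta$ and determinant $-1$. For $\theta\le\theta_0$, write its eigenvalues as $e^{i\varphi\pm l}$ and $-e^{-2i\varphi}$, and let $\chi=4\cosh^2l$. Then $2\bar\zeta=e^{i\varphi}(\sqrt\chi-e^{-3i\varphi})$. The modulus of this equation and the real part of its cube give
\[
2\sqrt\chi\cos3\varphi=\chi-3,\qquad 16\sigma=(\chi-1)(\chi-3)^2/\chi .
\]
The last expression has positive derivative for $\chi\ge4$, and $\ell(W_B)=6l$. If $\theta_*<\theta_0$, we conclude by continuity, since $e^{\ell(W_B)}$ is a simple eigenvalue of a matrix that is polynomial in $c$ and smooth in the $a_i$.

If $\theta_*=\theta_0$, then $\cos3\varphi=\frac14$, so the parabolic element $\rho_*(W_B)$ has a simple eigenvalue, with a positive eigenvector. For nearby parameters, the restriction of $W_B$ to the orthogonal of this eigenvector is a unit multiple of a matrix $W'\in\mathrm{SU}(1,1)$. Its trace $2\gamma$ is smooth and close to $2$. In the ideal group $\gamma=\cosh3l$, so $\partial_c\gamma>0$ near the limit. Since $\gamma\ge1$ at the end of the critical interval, $\gamma>1$ at $\theta_n$. We conclude with $\ell(W_B)=2\operatorname{arccosh}\gamma$.
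\end{proof}

\begin{lem}\label{lem_long}
Let $w_n$ be syllables of words admissible for $\rho_n$. Suppose that their lengths tend to infinity, and that they have the same first two letters and the same length modulo $3$. Let $\bB_n$ be the corresponding matrices of Proposition \ref{prop_derivative}.
\begin{enumerate}
\item Up to scalars, $\rho_n(w_n)$ and $\rho_*(w_n)$ converge to the same matrix of rank one. If $\theta_*=0$, the same holds uniformly when both parameters are replaced by a common $\theta$ in a small complex disk around $0$.
\item If the $w_n$ are alternating, then $\bB_n$ and $\partial_c\bB_n$, divided by a common scalar, converge to the same limits as for $\rho_*$. For $\rho_*$, this scalar is $O(|w_n|^4)$.
\item Suppose that the $w_n$ are cyclic. Let $x_n,y_n$ be unit vectors with bounded data, such that $\ip{\rho_n(w_n)x_n}{y_n}/\|\rho_n(w_n)\|$ stays away from $0$. Then
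\[
\liminf\frac1{|w_n|}\,\frac{\bx_n^*(\partial_c\bB_n)\by_n}{\bx_n^*\bB_n\by_n}>0 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Alternating syllables.} Let $w=1212\cdots$ have length $k\le p_3$. Let $\nu_j=\sin(j\pi/p_3)/\sin(\pi/p_3)$, or $\nu_j=j$ if $p_3=\infty$. Write $\alpha^{(j)}=\alpha_1$ for $j$ odd and $\alpha^{(j)}=\zeta\alpha_2$ for $j$ even. By induction,
\[
\rho(w)y=y-\sum_{j=1}^k\ip y{\alpha^{(j)}}\,(\nu_j\alpha_1+\nu_{j-1}\zeta\alpha_2).
\]
The sequence $\nu_0,\dots,\nu_k$ is nonnegative and concave. So its maximum and its alternating sum are $o(S)$, where $S=\sum\nu_j$. Hence $\rho(w)/S$ converges to
\[
y\mapsto-\tfrac12\ip y{\alpha_1+\zeta\alpha_2}(\alpha_1+\zeta\alpha_2),
\]
locally uniformly in $\theta\in\CC$. This limit is nonzero for $z\ne-1$. The same holds for $w^{-1}$, up to a scalar of modulus one.

Where $\sin\theta\ne0$, the matrix $\bB$ is $\rho_\theta(w)^{-1}\otimes\rho_{-\theta}(w)^{-1}$ written in a basis that does not depend on $w$. So $\bB/S^2$ converges there. Its entries are polynomials in $c$, so by the maximum principle they converge everywhere, with their derivatives. This proves (1) and (2) for alternating syllables.

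\emph{Cyclic syllables.} Up to at most two letters, $w_n=W^k$, where $W$ is a fixed conjugate of $W_B^{\pm1}$ and $k\to\infty$. If $\theta_*<\theta_0$, then $W$ has a simple dominant eigenvalue for all nearby parameters, both on $\CC^3$ and on the data. This gives (1). It also shows that the second quotient in (3) equals $k\,\partial_c\ell(W_B)+O(1)$, and we apply Lemma \ref{lem_WB}.

Let $\theta_*=\theta_0$. Keep the notation of Lemma \ref{lem_WB}, and let $\Pi$ be the projection onto the plane on which $W'$ acts. With the Chebyshev polynomials $U=U_{k-1}(\gamma)$ and $T=T_k(\gamma)$, a unit multiple of $W^k$ equals
\[
U\,(W'-\gamma)\Pi+T\,\Pi+e^{ik\psi}(1-\Pi),
\]
where $\psi$ is a smooth real function of the parameters. Since $\gamma\to1$ and $\gamma\ge1$, we have $U\ge k$ and $T/U\to0$. As $\rho_*(W)$ is parabolic, $(W'-\gamma)\Pi$ has a limit of rank one. This proves (1).

The change of basis defining the data is smooth near $\theta_0$. So, up to $O(1)$, the second quotient in (3) is the logarithmic derivative of the squared modulus of a matrix coefficient of $W^k$. By hypothesis, this coefficient is of order $U$. Since $T_k'=kU_{k-1}$, the quotient equals
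\[
(2+o(1))\,\partial_c\gamma\,\frac{U_{k-1}'(\gamma)}{U_{k-1}(\gamma)}+O(k),\qquad\text{where}\quad
\frac{U_{k-1}'(\gamma)}{U_{k-1}(\gamma)}=\sum_{j=1}^{k-1}\frac1{\gamma-\cos(j\pi/k)} .
\]
The last sum divided by $k$ tends to infinity, because $\int_0^\pi(1-\cos u)^{-1}du$ diverges.
\end{proof}

\part{Effective deformation}\label{part3}

\section{Statements and strategy of proof}\label{sect_strategy}

\subsection{Statements}

\begin{thm}\label{thm_main}
There are an integer $p_0$ and a constant $\kappa>0$ with the following property. If $p_0\le p_1\le p_2\le p_3\le\infty$ and $0<\theta<\theta_c$, then every admissible word $W$ is loxodromic and
\[
\frac{d}{d\theta}\ell_\theta(W)\le-\kappa\,b(W)\sin\theta .
\]
In particular, $\ell_\theta(W)$ is strictly decreasing on $[0,\theta_c]$, and Schwartz's monotonicity conjecture holds for these triples.
\end{thm}

\begin{cor}\label{cor_dim}
If moreover $p_3<\infty$, the Hausdorff dimension of the limit set of $\rho_\theta$, for the Carnot metric, is strictly increasing on $[0,\theta_c[$.
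\end{cor}

\subsection{Strategy of proof}

We have to show that the sum \eqref{eq_length} is positive. We will use a trapping condition (TR) and a compensation condition (CO), both for the ideal group, and a condition (SE) on the stability of endpoints. In the first two, $\sigma\in[\sigma_0,2]$, $y$ is a cusp and $v$ is another vertex.

\begin{itemize}
\item[(TR)] We have $P_v>0$, and the gate coordinates satisfy $\Delta\ge0$, $Y\ge0$ and $|X|\le\frac87$.
\item[(CO)] If $X>1$ in gate coordinates, the rim of the gate satisfies $h_{1/2}-h_\rim\ge4(X-1)$.
\item[(SE)] Let $(\rho_n)$ be a degenerating sequence, and let $W_n$ be admissible words with a marked cut of fixed type. Then $\rho_n(W_n)$ is loxodromic for large $n$. Let $x_n$ and $y_n$ be unit lifts of its attracting and repelling points, read at the cut.
\begin{enumerate}
\item Their data are bounded. They differ by $o(1)$ from the data of unit lifts of cusps $\hat x_n$ and $\hat y_n$ of $\rho_*$. These cusps lie respectively beyond and behind an edge of the gallery whose distance to the cut, in that direction, tends to infinity.
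\item The product $\ip{x_n}{y_n}$ stays away from $0$. So does $\ip{\rho_n(w_n)x_n'}{y_n}/\|\rho_n(w_n)\|$, where $w_n$ is the next syllable and $x_n'$ is a unit lift of the attracting point read at the next cut.
\end{enumerate}
\end{itemize}

\begin{rem}
Under (TR), the gate coordinates are bounded. Hence $P_v$ is comparable to the norm of the data of $y$ in the gate, and in any triangle at bounded distance from it.
\end{rem}

\section{Monotonicity: proof}\label{sect_proof}

In this section we admit the three conditions. For a real number $\tau$, write $\tau^\pm=\max(\pm\tau,0)$.

\begin{lem}\label{lem_local}
Consider a gallery for an ideal group with $\sigma\in[\sigma_0,2]$, and let $v(n)$ be the pivot of $\T_n$. Let $y$ be a cusp behind the edge $n-\frac12$, and $x\ne y$ a cusp beyond the edge $n+\frac32$. Then
\[
\tau_{n+1}^+-\tau_n^-\ \ge\ \frac3{14}\,\frac{P_{v(n)}(y)\,D_{n+1}^+(x)}{|\ip xy|^2}.
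\]
If moreover $v(n)=v(n+1)$, then $D_n(x)\ge50\,\sigma P_{v(n)}(x)$.
\end{lem}

\begin{proof}
Every edge is a rim for some vertex other than $y$. So $\eta\ge0$ on all edges by (TR) and \eqref{eq_phi}, and $\Phi\ge0$ on all triangles.

Let $v=v(n)$. We claim that $2\Phi_{n+1}(y)-\Phi_n(y)\ge\frac37P_v(y)$. If $y=v$, all the terms vanish. Otherwise, $\T_n$ and $\T_{n+1}$ have indices $k\ge1$ and $k+1$ in gate coordinates at $v$. By \eqref{eq_phi},
\[
2\Phi_{k+1}-\Phi_k\ge2(2k+1-2X)-\lambda_{k+1}\ge\tfrac37 ,
\]
since $X\le\frac87$, $\lambda_2\le1$ and $\lambda_{k+1}\le2$.

Now consider $x$. If $x=v$, then $D_n(x)=0$. Otherwise, take gate coordinates for $x$ at $v$, in which $\T_n$ has an index $k\ge1$. By \eqref{eq_Q} and \eqref{eq_h},
\begin{equation}\label{eq_D}
D_n(x)=64\,\sigma P_v(x)\,(k-X).
\end{equation}
If $v(n+1)=v$, we can choose the gate so that $k\ge2$, which gives the last statement. Hence, if $D_n(x)<0$, then $X>1$, and $\T_{n+1}$ is a gate that the gallery leaves through its rim. Condition (CO) then says that $D_{n+1}(x)\ge2|D_n(x)|$.

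In all cases $D_n^-\le\frac12D_{n+1}^+$. Therefore $\Phi_{n+1}D_{n+1}^+-\Phi_nD_n^-\ge(\Phi_{n+1}-\frac12\Phi_n)D_{n+1}^+$, and we apply the claim.
\end{proof}

To pass to finite orders, we divide a periodic gallery with long blocks into \emph{sections}. A section consists of $j\ge0$ short blocks followed by a long block of $K\ge2$ triangles. We number its triangles $\T_{1-j},\dots,\T_K$, and define its \emph{weight}, computed with the fixed points of the word, by
\[
\Sigma=\sum_{k=1-j}^K(\tau_k^+-\tau_{k-1}^-)=\sum_{k=1-j}^K\tau_k+\tau_K^--\tau_{-j}^- .
\]
Over a period, the weights add up to $\sum\tau_k$ and the numbers $j+1$ add up to $b(W)$.

\begin{prop}\label{prop_sections}
Let $(\rho_n)$ be a degenerating sequence, and choose a section in the gallery of an admissible word $W_n$ for each $n$. After passing to a subsequence, one of the following holds.
\begin{enumerate}
\item The numbers $j$ and $K$ are constant, and $\liminf\Sigma\ge0$. The inequality is strict if the block containing $\T_0$ has bounded length.
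\item The number $j$ is constant, $K\to\infty$ and $\liminf\Sigma>0$.
\item We have $j\to\infty$ and $\liminf\Sigma/j>0$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that the types of the cuts are constant, and that $j$ and $K$ are constant or tend to infinity. By (SE), each term $\tau_k$ at bounded distance from a cut is bounded. It differs by $o(1)$ from the same term computed for $\rho_*$ with the cusps $\hat x_n$ and $\hat y_n$. So Lemma \ref{lem_local} holds for these terms, up to $o(1)$.

\emph{First case.} All the summands $\tau_k^+-\tau_{k-1}^-$ are at least $o(1)$. Since $v(1)=v(2)$, the summand $\tau_1^+-\tau_0^-$ is at least a positive constant times $P_{v(0)}(\hat y_n)P_{v(1)}(\hat x_n)$, up to $o(1)$. The second factor stays away from $0$ by (TR), because $\T_{K+1}$ is a gate for $\hat x_n$ at bounded distance. For the same reason, so does the first factor if the block of $\T_0$ has bounded length.

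\emph{Second case.} Read in $\T_1$, the cusps $\hat x_n$ converge to the pivot $v(1)$, since their gates at this vertex go to infinity. The function $D_1$ vanishes at $v(1)$. So $\tau_1\to0$, and $\tau_0^-\to0$ by Lemma \ref{lem_local}. The summands with $k\le0$ are at least $o(1)$. Hence $\Sigma\ge\sum_{k=1}^K\tau_k+o(1)$.

Apply \eqref{eq_sum} between $\T_1$ and $\T_K$. By Lemma \ref{lem_long}(2) and (SE), the sum $\sum_{k=1}^K\tau_k$ is bounded. It differs by $o(1)$ from the same sum for $\rho_*$, computed with the cusp $\hat y_n$ of the cut $\T_1$ and the cusp $\hat x_n$ of the cut $\T_K$. Scale these cusps so that $P_{v(1)}=1$; their data at these cuts remain bounded. By \eqref{eq_phi} and \eqref{eq_D},
\[
(k-\tfrac87)^2-1\le\Phi_k(\hat y_n)=O(k^2)\quad(k\ge2),\qquad D_k(\hat x_n)\ge64\sigma(K-k-\tfrac17).
\]
Since $\Phi_k\ge0$ for all $k$, the sum of the numerators is at least a positive constant times $K^4$. The common denominator is $O(K^4)$ by Lemma \ref{lem_long}(2). So $\liminf\Sigma>0$.

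\emph{Third case.} As we have just seen, the long block contributes a bounded amount. Apply \eqref{eq_sum} between the cuts $\T_{-j}$ and $\T_1$. The boundary terms are bounded by (SE), and the main term is at least a positive constant times $j$ by Lemma \ref{lem_long}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
The inequality to prove is $\partial_c\ell(W)\ge\kappa\,b(W)$. Suppose that no pair $(p_0,\kappa)$ works. Then there are a degenerating sequence $(\rho_n)$ and admissible words $W_n$ such that $\rho_n(W_n)$ is not loxodromic or $\partial_c\ell(W_n)<b(W_n)/n$.

By Lemma \ref{lem_WB}, $W_n$ is not conjugate to a power of $W_B$ for large $n$. So it has a cut, and it is loxodromic by (SE). By \eqref{eq_length}, there are two consecutive sections whose weights satisfy
\[
\Sigma+\Sigma'<(j+j'+2)/n .
\]
Apply Proposition \ref{prop_sections} to both. If $j$ or $j'$ tends to infinity, this inequality fails for large $n$. Otherwise both weights have nonnegative lower limits. If one of the two long blocks has unbounded length, its section is in the second case. If not, the second section is in the first case, with strict inequality. Either way $\liminf(\Sigma+\Sigma')>0$, a contradiction.

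The statement on the closed interval follows from the continuity of $\ell_\theta(W)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_dim}]
For an admissible word, $b(W)\ge|W|/p_3$. So, for $\theta<\theta'\le\theta_c$,
\[
\ell_\theta(W)-\ell_{\theta'}(W)\ge\kappa(\cos\theta-\cos\theta')\,|W|/p_3 .
\]
Taking $\theta'=\theta_c$, translation lengths grow linearly with the word length of conjugacy classes. For a hyperbolic group, this implies that the orbit maps are quasi-isometric embeddings \cite{DGLM}. So $\rho_\theta$ is convex cocompact for $\theta<\theta_c$.

Since $\ell_\theta(W)=O(|W|)$, the same inequality gives $\ell_{\theta'}\le(1-\varepsilon)\ell_\theta$ for some $\varepsilon>0$. Hence the exponential growth rate of the number of closed geodesics, in a torsion-free subgroup of finite index, is strictly increasing. For convex cocompact groups this rate is the critical exponent \cite{CK}, which is the Hausdorff dimension of the limit set up to a fixed normalization \cite{Co}.
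\end{proof}

\section{The trapping region (TR)}\label{sect_TR}

Fix a cusp $y$. We work with $\sigma\in\,]\sigma_0,2]$, and reach $\sigma_0$ at the end by continuity. A chain of linked corners follows the axis of a conjugate of $W_B$. The next condition is constant along such a chain, by Lemma \ref{lem_corners}.

\begin{defn}
A corner is \emph{good} if $\Psi\ge0$ or $16\Psi+C\ge0$.
\end{defn}

\subsection{A barrier}

For $0\le Y\le1$, define
\[
E=\tfrac12(\lambda N-\mu),\qquad f=\lambda-\tfrac14\mu^2+\tfrac\sigma2\bigl(N-\tfrac12\mu\bigr)^2,\qquad g=-16E-f .
\]
We will use the identity
\begin{equation}\label{eq_id}
\frac{(tA-B)^2}{1+t}=tA^2+B^2-\frac\beta2(A+B)^2 .
\end{equation}
With $A=Y^2$ and $B=1+2Y$, it gives $f=\frac{13}{16}-\frac54Y+\frac1{16}tY^4-\frac1{32}\beta\mu^4$. Hence
\begin{align}
8E&=tY^2(1-Y)-5Y-3,\notag\\
g&=\tfrac{83}{16}+\tfrac{45}4Y-tY^2\bigl(2-2Y+\tfrac1{16}Y^2\bigr)+\tfrac1{32}\beta\mu^4 .\label{eq_g}
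\end{align}
The values $E_0$ and $g_0$ at the critical parameter $t_0$ factor as
\begin{equation}\label{eq_g0}
8E_0=-\tfrac13(5Y-3)^2(5Y+1),\qquad g_0=(5Y-3)^2\,\frac{3583+19790Y-625Y^2}{6144}.
\end{equation}
As functions of $t$, both $-E$ and $g$ are concave, positive at $0$ and nonnegative at $t_0$. So $E<0$ and $g>0$ for $t<t_0$.

\begin{notat}
Around a vertex $v$, let $s=1-X$ and $e=e_1=\mu+\delta_0$.
\end{notat}

\begin{lem}\label{lem_barrier}
Suppose that $\Delta\ge0$, $Y\ge0$ and $e\ge0$, and that the corner of $\T_1$ at $v$ is good. Then $e>0$ and $X\le\frac87$. If $s\le0$, then
\begin{equation}\label{eq_barrier}
14|s|e+g\le e^2\le\mu^2 .
\end{equation}
\end{lem}

\begin{proof}
Assume that $s\le0$ or $e=0$. We have $R=\mu s-e$, so $|R|\ge\mu|s|$. Then $\Delta\ge0$ gives $s^2\le N$. By \eqref{eq_psi},
\[
\Psi_1=E-|s|e-\tfrac12\mu s^2<0 ,
\]
and \eqref{eq_slopes} gives $e\le\mu$. By \eqref{eq_eta}, \eqref{eq_C} and $\sigma N\le\frac12$,
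\[
C_1\le\lambda-\tfrac14\mu^2+(s-e)^2+\tfrac\sigma2\bigl(s^2+N-\tfrac12\mu\bigr)^2\le f+(|s|+e)^2+s^2 .
\]
Since the corner is good, $0\le16\Psi_1+C_1\le-g-14|s|e+e^2$. This is \eqref{eq_barrier}. As $g>0$, it excludes $e=0$. It also gives $|s|\le e/14\le\frac17$.
\end{proof}

\begin{lem}\label{lem_far}
Suppose that $\Delta\ge0$, $Y\ge0$, $|\delta_0|\le\mu$ and $|X|\le\frac87$. Then the corner of $\T_k$ at $v$ is good for all $|k|\ge3$.
\end{lem}

\begin{proof}
If $k$ is odd, then $|e_k|\ge2\mu\ge\lambda_k>0$, so $\Psi_k\ge0$ by \eqref{eq_slopes}.

Let $k$ be even and $\Psi_k<0$. Then $|m|\ge\frac{20}7$, and \eqref{eq_slopes} gives $|e_k|<\lambda\le1$ and $16\Psi_k\ge8e_k^2-8$. We have $|\delta_k|\le2|m|+1\le m^2-\frac14$, so $\eta_{k\pm1/2}\ge0$ by \eqref{eq_eta}. By \eqref{eq_C},
\[
16\Psi_k+C_k\ge8e_k^2-8+\tfrac34+(m-e_k)^2\ge\tfrac89m^2-\tfrac{29}4\ge\tfrac{3200}{441}-\tfrac{29}4>0 .\qedhere
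\]
\end{proof}

\subsection{The induction}

\begin{prop}\label{prop_induction}
For every vertex $v\ne y$ and every $\sigma\in\,]\sigma_0,2]$, we have $P_v>0$ and all the corners at $v$ are good. The gate coordinates satisfy $\Delta\ge0$, $Y\ge0$ and $|\delta_0|\le\mu$.
\end{prop}

\begin{proof}
We argue by induction on the number of edges separating $v$ from $y$, for all $\sigma$ at once. If $v$ is adjacent to $y$, we may take $(X,Y,R)=(\frac12,0,-\frac12)$. Then $\Delta=\delta_0=0$. Moreover $2\Psi_k$ equals $k^2-2k$ for even $k$ and $k^2-1$ for odd $k$, so the statement holds.

Otherwise, let $\T'$ be the gate of $v$, and let $v_+,v_-$ be the endpoints of its rim. Let $\T$ be the other triangle containing this rim, and $o$ its third vertex. The statement is known for $v_+$ and $v_-$, and also for $o$ unless $o=y$. Each side of $\T$ or $\T'$ is a rim for one of these three vertices. So $\eta\ge0$ on these sides, and $\Phi,\Phi'\ge0$. We use the notation of Lemma \ref{lem_corners} for the corners at $o$ and $v$, without normalizing $y$, and we set $O=\mu'-\mu$.

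\emph{Step 1: if $O\ge0$, then $P_v>0$, $\Delta\ge0$ and $Y\ge0$ at $v$.} By \eqref{eq_mu}, $\Delta'\ge0$ and $J'\ge0$. The inequality $P_v>0$ is clear for the Fuchsian parameter $\sigma=2$. For another parameter, $P_v=0$ would make $y$ proportional to the cusp $v$. Then $J'=\Phi'=0$ and $\Phi>0$, so $O<0$. Finally, $J'=2YP_v$.

\emph{Step 2: a sufficient condition for $O\ge0$.} If $o\ne y$, let $k$ be the index of $\T$ in gate coordinates at $o$. We have $k\ne0$. If $o=y$ or $k$ is odd, then $J\le0$, and $O\ge0$ by \eqref{eq_mu}.

Let $\delta$ be the difference of the values of $\eta$ on the two sides of $\T'$ at $v$. Up to sign, it is also the difference for the two sides of $\T$ at $o$. If $k$ is even, \eqref{eq_slopes} and the induction hypothesis give $|\delta|\ge\mu$. Thus, in all cases,
\[
|\delta|\le\mu'\quad\Longrightarrow\quad O\ge0 .
\]

\emph{Step 3: the inequality $|\delta|\le\mu'$ holds for $\sigma=2$.} Here $N=\frac14$, and $X$ is the real coordinate of $y$ in the upper half-plane. So $|X|\le\frac12$ at every gate. If $k$ is even, then $\Phi\ge2P_o$ by \eqref{eq_phi}, while $J\le2P_o$. So $O\ge0$ in this case as well. By Step 1, the gate coordinates at $v$ satisfy $Y\ge0$ and $|R|\le\frac12$. Hence $|\delta_0|\le\frac12(1+Y)+\frac12\le1+Y$.

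\emph{Step 4: it holds for all $\sigma$.} The set of $\sigma\in\,]\sigma_0,2]$ for which $|\delta|\le\mu'$ is closed and contains $2$. The corners at $v$ with indices $0,\pm1,\pm2$ are joined by at most two links to corners at $v_+$ or $v_-$, so they are good. At a point of our set, Steps 1 and 2 allow us to apply Lemma \ref{lem_barrier} for both directions of numbering. We obtain $|\delta|<\mu'$ and $|X|\le\frac87$. So the set is open, and it is the whole interval. The remaining corners are good by Lemma \ref{lem_far}.
\end{proof}

Together with Lemma \ref{lem_barrier}, this proves (TR) for $\sigma>\sigma_0$. As $\sigma\to\sigma_0$, the data of $y$ in the gate, divided by $P_v$, stay bounded, and the data have a nonzero limit. So $P_v>0$ at $\sigma_0$, and (TR) holds there by continuity.

\section{Compensation (CO)}\label{sect_CO}

By continuity, we may assume that $t<t_0$. Let $X>1$, so that $s<0$. By Proposition \ref{prop_induction}, the inequalities \eqref{eq_barrier} hold. They give
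\begin{equation}\label{eq_e}
7|s|+\sqrt g\le e\le\mu .
\end{equation}
We first show that this can only happen in a narrow range of parameters.

\begin{lem}\label{lem_range}
We have $t>19$ and $\frac13<Y<\frac9{10}$. Moreover, with $\varrho=(t_0-t)Y^2$,
\[
g\ge g_0+2\lambda\varrho,\qquad \sqrt{g_0}\ge\tfrac{32}{25}\,|5Y-3| .
\]
\end{lem}

\begin{proof}
We know that $g\le\mu^2$. If $t\le19$, then \eqref{eq_g} and $2Y(1-Y)\le\frac12$ give $g\ge4+\frac74Y>\mu^2$. If $Y\le\frac13$, then $t_0Y(2-2Y+\frac1{16}Y^2)<19$, so $g\ge\frac{83}{16}-\frac{31}4Y>2>\mu^2$. Hence $t>19$ and $Y>\frac13$. Next,
\[
g-g_0=(t_0-t)\Bigl(2\lambda Y^2+\frac{Y^4}{16}-\frac{\mu^4}{16(1+t)(1+t_0)}\Bigr).
\]
Since $\mu^4\le256Y^4$ and $(1+t)(1+t_0)>256$, this is at least $2\lambda\varrho$. The last factor of $g_0$ in \eqref{eq_g0} is increasing on $[0,1]$, and it exceeds $1.64>(\frac{32}{25})^2$ at $\frac13$. Finally, $\frac{32}{25}(5Y-3)\le\sqrt g\le1+Y$ gives $Y<\frac9{10}$.
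\end{proof}

In particular, $\sigma<\frac1{10}$ and $\frac\beta2>\frac{19}{20}$. Let $D=h_{1/2}-h_\rim$. We use $h_\rim=d_\rim+2\eta_\rim$ and Proposition \ref{prop_star}, with $m=-X$ and $\delta_0=e-\mu$. This gives
\[
D=\mu X^2-X+YN+\tfrac14\lambda^2-\tfrac\sigma2\bigl(X^2-1+N+\tfrac12\mu\bigr)^2-\tfrac\beta2(\mu-e)^2 .
\]
Let $G$ be the value of this expression for $X=1$ and $e=0$. By \eqref{eq_id}, with $A=Y^2$ and $B=-3-2Y$,
\[
G=\tfrac1{16}tY^3(4-Y)-\tfrac5{16}-\tfrac1{32}\beta\mu^3(7-Y).
\]
We then have
\[
D=G+\tfrac\beta2e(2\mu-e)-|s|+(X^2-1)\Bigl(\mu-\tfrac\sigma2(X^2-1+2N+\mu)\Bigr).
\]
The last bracket is positive, because $\sigma N\le\frac12$, $\sigma<\frac1{10}$ and $X\le\frac87$. Using \eqref{eq_e}, we obtain
\begin{equation}\label{eq_last}
D-4|s|\ \ge\ G+\tfrac{19}{20}\mu e-5|s|\ \ge\ G+\tfrac{19}{20}\mu\sqrt g .
\end{equation}

Let $G_0$ be the value of $G$ at $t_0$, where $\beta=\frac{125}{64}$. Since $\beta$ increases with $t$ and $Y(4-Y)\le3$, we have $G\ge G_0-\frac3{16}\varrho$. As a function of $Y$, it satisfies $G_0(\frac35)=0$ and $G_0'(\frac35)=\frac{25}4$. On $[\frac13,1]$,
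\[
G_0''=\tfrac{125}4Y(2-Y)-\tfrac{375}{512}(1+Y)(3-Y)>0 .
\]
By convexity,
\[
G\ge\tfrac54(5Y-3)-\tfrac3{16}\varrho .
\]

\paragraph{First case: $Y\ge\frac35$.} By Lemma \ref{lem_range}, $\mu\sqrt g\ge g\ge2\lambda\varrho\ge\frac15\varrho$. Since $\frac{19}{100}>\frac3{16}$, the right side of \eqref{eq_last} is nonnegative.

\paragraph{Second case: $Y<\frac35$.} Since $\sqrt{g_0}\le\sqrt g\le\mu$, Lemma \ref{lem_range} gives
\[
\mu\sqrt g\ge\mu\sqrt{g_0}+\tfrac12(g-g_0)\ge\tfrac{128}{75}(3-5Y)+\tfrac25\varrho .
\]
Since $\frac{19}{20}\cdot\frac{128}{75}>\frac54$ and $\frac{19}{20}\cdot\frac25>\frac3{16}$, the right side of \eqref{eq_last} is again nonnegative.

\medskip
In both cases $D\ge4|s|$, which is (CO).

\section{Stability of the endpoints (SE)}\label{sect_SE}

Fix a degenerating sequence $(\rho_n)$. For each type of cut, let $\Lambda^+\subset\mathbb{CP}^2$ be the closure of the set of cusps of $\rho_*$ beyond the second edge after the cut. Let $\Lambda^-$ be the closure of the set of cusps behind the second edge before it. Both sets are read at the cut.

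\begin{lem}\label{lem_disjoint}
The sets $\Lambda^+$ and $\Lambda^-$ are disjoint.
\end{lem}

\begin{proof}
By symmetry, suppose that the cut is the first triangle $\T_1$ of a long block with pivot $v$. The two edges are the rim of $\T_0$ and the edge $\frac52$ at $v$. By (TR), the points of $\Lambda^-$ satisfy $P_v>0$ and $X\le\frac87$. The points of $\Lambda^+$ other than $v$ satisfy $X\ge3-\frac87$.
\end{proof}

Distinct null lines are not orthogonal. So we can choose $\varepsilon>0$ such that, for each type, the closed $\varepsilon$-neighbourhood $\mathcal U$ of $\Lambda^+$ avoids all the lines $y^\perp$ with $y\in\Lambda^-$. In what follows, $w$ is a word between two cuts. The matrix $\rho_*(w)$ maps the set $\Lambda^+$ of the final cut into that of the initial cut, and its inverse does the opposite for $\Lambda^-$.

\begin{lem}\label{lem_contraction}
There is an integer $L$ such that, for large $n$, the following holds. If $w$ consists of $L$ consecutive syllables of a word admissible for $\rho_n$, then $\rho_n(w)$ maps the set $\mathcal U$ of the final cut into the interior of that of the initial cut, with Lipschitz constant at most $\frac12$.
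\end{lem}

\begin{proof}
The representation $\rho_*$ is discrete and faithful, by the theorem of Goldman--Parker and Schwartz. So, as the length of $w$ tends to infinity, any projective limit of $\rho_*(w)$ has the form $u\mapsto\ip uy\,x$, with $x$ and $y$ null. The inverses converge to $u\mapsto\ip ux\,y$. The sets $\Lambda^\pm$ have more than one point. Therefore
\begin{equation}\label{eq_limit}
x\in\Lambda^+\text{ for the initial cut},\qquad y\in\Lambda^-\text{ for the final cut}.
\end{equation}
Such a limit is defined and constant on $\mathcal U$. Hence, for $L$ large, all the matrices $\rho_*(w)$ with $L$ syllables map $\mathcal U$ into the $\frac\varepsilon2$-neighbourhood of $\Lambda^+$, with Lipschitz constant at most $\frac14$. So do their projective limits.

Now let $w_n$ be a sequence of words with $L$ syllables. After passing to a subsequence, each syllable is constant or satisfies Lemma \ref{lem_long}(1). So it has the same projective limit under $\rho_n$ and $\rho_*$. By \eqref{eq_limit} and Lemma \ref{lem_disjoint}, each of these limits is defined on $\Lambda^+$ and maps it into the preceding $\Lambda^+$. Their product is thus nonzero, and it is the common limit of $\rho_n(w_n)$ and $\rho_*(w_n)$. The lemma follows.
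\end{proof}

\begin{proof}[Proof of (SE)]
By Lemma \ref{lem_contraction}, $\rho_n(W_n)^L$ is a contraction of $\mathcal U$ into its interior. So $\rho_n(W_n)$ is loxodromic, and its attracting point $x_n$ lies in $\mathcal U$.

Fix $k$. Let $w_n^k$ consist of the first $kL$ syllables after the cut, and let $u$ be a cusp in the set $\Lambda^+$ of its final cut, chosen once for each type. The point $\rho_n(w_n^k)u$ is within $O(2^{-k})$ of $x_n$. By the proof of the lemma, its distance to the cusp $\rho_*(w_n^k)u$ tends to $0$. Letting $k$ tend slowly to infinity with $n$, we obtain cusps $\hat x_n$ as required, with $\operatorname{dist}(x_n,\hat x_n)\to0$. The reversed words give $\hat y_n$.

The limit points of $x_n$ and $y_n$ thus lie in $\Lambda^+$ and $\Lambda^-$. With Lemma \ref{lem_disjoint} and \eqref{eq_limit}, this proves part (2). If $\theta_*>0$, the data are continuous functions of the vector and of $\theta$, and part (1) is proved as well.

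If $\theta_*=0$, the definition of the data involves a division by $\sin\theta$, and one more argument is needed. By Lemma \ref{lem_long}(1), the construction above works uniformly for $\theta$ in a small complex disk around $0$. We compare the representation having the orders of $\rho_n$ with the ideal one, at the same $\theta$. Normalize the vectors by $u_1+u_2+u_3=1$. This is possible on $\mathcal U$ for small $\varepsilon$, since the real null vectors of $\rho_*$ have coordinates of a single sign.

We obtain uniformly bounded holomorphic maps $x_n(\theta)$ and $\hat x_n(\theta)$, whose difference tends uniformly to $0$. For real $\theta$, their coordinates satisfy $\overline{u_i(\theta)}=u_i(-\theta)$. So their data extend holomorphically to the disk. For instance,
\[
\eta_1=\frac{\zeta u_2(\theta)u_3(-\theta)-\zeta^{-1}u_2(-\theta)u_3(\theta)}{2i\sin\theta},
\]
and the numerator vanishes at $0$. By the Cauchy estimates, the data are bounded and equicontinuous on a smaller disk, and their difference tends to $0$. Hence the data of $x_n(\theta_n)$ and of $\hat x_n(0)$ differ by $o(1)$. The same argument applies to $y_n$.
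\end{proof}

The three conditions are now established, and the proof of Theorem \ref{thm_main} is complete.

\end{document}
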